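# Infinite energy cascades for the cubic Schrödinger equation on almost every waveguide

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing cubic Schrödinger equation on the product of the line with a flat two-dimensional torus. For almost every torus and every $1<s<5/4$, we prove that a Baire generic solution is unbounded in $H^s$. In particular, Diophantine waveguides carry infinite energy cascades issued from arbitrarily small data. This contrasts with the theorem of Camps and Staffilani, which excludes such cascades for small, regular and spatially localized data.

## 1. Introduction

### 1.1. Motivations

Bourgain [Bou00] asked whether a solution of a defocusing Schrödinger equation in a confined geometry can have an unbounded $H^s$ norm for some $s>1$. Such a solution is called an *infinite energy cascade*. We investigate whether cascades need a domain with special arithmetic, or exist on typical domains as well. Our model is

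$$
i\partial_tU+\partial_x^2U+\operatorname{div}(\mathrm A\nabla_y)U=|U|^2U,\qquad (x,y)\in\mathbb R\times\mathbb T^d, \tag{NLS}
$$

where $\mathbb T=\mathbb R/2\pi\mathbb Z$ and the symmetric positive definite matrix $\mathrm A$ describes the shape of the torus.

For $\mathrm A=\mathrm{Id}$ and $2\le d\le4$, Hani, Pausader, Tzvetkov and Visciglia [HPTV15] constructed cascades from the rectangles of $\mathbb Z^d$. These exact resonances disappear for a typical $\mathrm A$. Indeed, almost every matrix is *admissible*: for some $c,\tau>0$,

$$
|\alpha^\intercal\mathrm A\beta|\ge c\,|\alpha|^{-\tau}|\beta|^{-\tau}\qquad\text{for all }\alpha,\beta\in\mathbb Z^d\setminus\{0\}.
$$

For admissible matrices and $s$ above a threshold $s_0\ge d/2+2\tau$, Camps and Staffilani [CS24] proved that solutions remain bounded in $H^s$. Their data are small in a norm that controls both $\|U\|_{H^s}$ and $\|xU\|_{L^2_xH^s_y}$.

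Their theorem suggests that a generic perturbation of the torus destroys the cascades. We show that, in the phase space $H^s$ itself, it does not.

### 1.2. Context

**1.2.1. The square torus.** Colliander, Keel, Staffilani, Takaoka and Tao [CKSTT10] found solutions on $\mathbb T^2$ whose $H^s$ norm goes from arbitrarily small to arbitrarily large values. Hani [Han14] obtained unbounded orbits for the resonant system, and [HPTV15] realized such orbits on the waveguide. Recently, Chen [Che26] constructed infinite cascades on the square torus itself, for every $s>1$. All these constructions use exactly orthogonal lattice vectors.

**1.2.2. Irrational tori.** Giuliani and Guardia [GG22] used quasi-resonances to obtain growth by any finite factor on almost every rectangular two-torus. Their result for small data requires periods in a set of measure zero. Other works on irrational tori point toward stability [DG19, SW20, BC24], as do those on irrational waveguides [WY22, CS24]. We know of no earlier unbounded orbit of (NLS) for an admissible matrix.

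**1.2.3. Data without spatial decay.** Ifrim and Tataru [IT23] developed a global theory for one-dimensional defocusing cubic equations with small, non-localized data. Such solutions need not decay like $t^{-1/2}$, since new waves may keep arriving from far away. Our construction exploits this possibility.

### 1.3. Set up and main results

We write $\Delta_{\mathrm A}=\partial_x^2+\operatorname{div}(\mathrm A\nabla_y)$ and $\|U\|_{H^s}=\|(1-\Delta_{\mathrm A})^{s/2}U\|_{L^2}$, where $\mathbb T^d$ has measure one. "Almost every" refers to Lebesgue measure on positive definite matrices. When $d=2$, the equation is globally well-posed in $H^s$ for $s\ge1$ (see Appendix A).

**Theorem 1.1 (Infinite cascades).** *Let $d=2$. For almost every $\mathrm A$ and every $1<s<\frac54$, the data whose solution satisfies*

$$
\limsup_{t\to+\infty}\|U(t)\|_{H^s}=+\infty
$$

*form a dense $G_\delta$ subset of $H^s(\mathbb R\times\mathbb T^2)$.*

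We deduce this from a finite-time statement, valid in all dimensions.

**Theorem 1.2 (Norm explosion).** *Let $d\ge2$. For almost every $\mathrm A$ the following holds. Given $1<s<\frac54(d-1)$ and $\varepsilon,R>0$, there are $T>0$ and a solution $U\in C([0,T];H^\infty)$ of (NLS), with $U(0)\in C_c^\infty(\mathbb R\times\mathbb T^d)$, such that*

$$
\|U(0)\|_{H^s}\le\varepsilon,\qquad \|U(T)\|_{H^s}\ge R .
$$

**Remark 1.3.** Theorem 1.1 and the theorem of [CS24] both apply to almost every waveguide. We drop two hypotheses of [CS24], the weight and the high regularity. We do not know whether cascades exist for large $s$ when only the weight is dropped. We do not claim that $5/4$ is optimal, and we obtain no growth rate.

**Remark 1.4.** Let $d\ge3$ and $\frac{d+1}2<s<\frac54(d-1)$. The same proof shows that, for almost every $\mathrm A$, the data whose forward solution is global and bounded in $H^s$ form a meagre set.

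### 1.4. Idea of the proof

Take $d=2$. At frequency $N$, a typical torus has quartets of modes whose resonance function has size $v^2$, with $v$ almost as small as $N^{-1}$. We make these quartets exactly resonant by giving the waves velocities of order $v$ along $\mathbb R$. A chain of such quartets, in the spirit of [CKSTT10], increases the Sobolev norm.

The difficulty is that waves with different velocities separate. A collision between packets of mass $m$ has relative effect $m/v$. Small data have $m\le N^{-2s}\ll v$, so this effect is negligible.

We therefore add a component independent of $y$, whose $H^s$ norm is comparable to its $L^2$ norm. It consists of a modulated packet at rest, crossed by weak beams from both sides. Together they open a spectral gap for the high modes, and a defect in the modulation creates one bound state in the gap. This state stays in place although it contains all the velocities required by the resonances. The high modes interact in it until the transfer is complete. When $s<5/4$, the whole trap has arbitrarily small mass.

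Several ingredients are borrowed:

- The trap is inspired by stationary light in atomic media [AL02, BZL03].
- The bound state is a version of the Jackiw–Rebbi zero mode [JR76]; see also [FLW17].
- The nonlinear errors are handled by the slow manifold method of Neishtadt and MacKay; see [KW16].
- The passage to (NLS) is multiphase geometric optics, as in [CDS10].
- The use of Baire's theorem for unbounded orbits follows [Han14, GéG17].

### 1.5. Organization of the paper

Section 2 selects the frequencies and reduces (NLS) to a transport system. Section 3 builds the trap and an approximate solution. Section 4 produces an exact solution and proves the theorems. Appendix A contains three standard arguments.

### 1.6. Notations

We set $\langle\alpha,\beta\rangle_{\mathrm A}=\alpha^\intercal\mathrm A\beta$ and $|\alpha|_{\mathrm A}^2=\langle\alpha,\alpha\rangle_{\mathrm A}$. Hermitian products are linear in the first argument. The number $J$ of quartets is fixed before $N\to\infty$. Implicit constants may depend on $\mathrm A$, $J$ and the fixed exponents, but not on $N$.

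## 2. Preparations

### 2.1. Small divisors of a typical torus

We need small divisors with prescribed directions and prescribed size. We find them by a variance computation of the kind used in [Sar97].

**Lemma 2.1.** *Let $0<\gamma<2(d-1)$. There is an infinite set $\mathcal I\subset\mathbb N$ such that almost every $\mathrm A$ has the following property. If $\alpha^*,\beta^*\in\mathbb R^d\setminus\{0\}$ are $\mathrm A$-orthogonal and $\vartheta\in\mathbb R$, there are $\alpha_N,\beta_N\in\mathbb Z^d$ with*

$$
\frac{\alpha_N}N\to\alpha^*,\qquad\frac{\beta_N}N\to\beta^*,\qquad N^\gamma\langle\alpha_N,\beta_N\rangle_{\mathrm A}\to\vartheta\qquad(N\to\infty,\ N\in\mathcal I).
$$

*Proof.* For $u=(\alpha,\beta)$, consider the linear form $\ell_u(\mathrm A)=\langle\alpha,\beta\rangle_{\mathrm A}$ on symmetric matrices. Let $\chi\ge0$ be continuous and supported in a small neighborhood of a linearly independent pair. Let $h\in C_c(\mathbb R)$ be nonnegative with integral one. Put $\epsilon=N^{-2-\gamma}$, $h_\epsilon=\epsilon^{-1}h(\cdot/\epsilon)$, and

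$$
Z_N(\mathrm A)=N^{-2d}\sum_{u\in N^{-1}\mathbb Z^{2d}}\chi(u)h_\epsilon(\ell_u(\mathrm A)),\qquad Y_\epsilon(\mathrm A)=\int\chi(u)h_\epsilon(\ell_u(\mathrm A))\,du .
$$

Since $\nabla_u\ell_u(\mathrm A)\neq0$, the functions $Y_\epsilon$ converge locally uniformly on the positive definite cone to a continuous function $Y$. Moreover, $Y(\mathrm A)>0$ if $\chi$ is positive at an $\mathrm A$-orthogonal pair. We claim that $Z_N\to Y$ in $L^2_{\rm loc}$.

Let $f\ge0$ be continuous and compactly supported in the cone. The integral $\int h_\epsilon(\ell_u)f\,d\mathrm A$ converges uniformly in $u\in\operatorname{supp}\chi$ to a continuous function. By convergence of Riemann sums, $\int Z_Nf\to\int Yf$. It remains to show that

$$
\limsup_{N\to\infty}\int Z_N^2f\le\int Y^2f. \tag{2.1}
$$

Expanding the square leads to the kernel $k_\epsilon(u,u')=\int h_\epsilon(\ell_u)h_\epsilon(\ell_{u'})f\,d\mathrm A$. Let $\varrho$ be the angle between the lines $\mathbb R\ell_u$ and $\mathbb R\ell_{u'}$, and fix $\varrho_0>0$. On $\{\varrho\ge\varrho_0/2\}$ the kernel converges uniformly to a continuous function. Comparing Riemann sums with integrals again, the pairs with $\varrho\ge\varrho_0$ contribute at most $\int Y_\epsilon^2f+o(1)$.

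For the other pairs we use the bound $k_\epsilon\lesssim1/\max(\varrho,\epsilon)$ and count. The map $(\mathbb R\alpha,\mathbb R\beta)\mapsto\mathbb R\ell_u$ is multiplication of two linear forms, so it is an immersion at independent pairs. An angle at most $\varrho$ therefore forces angles $O(\varrho)$ between $\alpha,\alpha'$ and between $\beta,\beta'$.

Consider the integer vectors $n=N\alpha$ and $n'=N\alpha'$. We may assume $|n_1|\sim|n_1'|\sim N$, and we have $|n_in_1'-n_i'n_1|\lesssim\varrho N^2$. If $g=\gcd(n_1,n_1')$, this determinant is a multiple of $g$ and takes each value $O(g)$ times. The number of pairs $(n,n')$ is thus

$$
\lesssim\sum_{g\lesssim N}(N/g)^2(g+\varrho N^2)^{d-1}\lesssim N^{2d}\varrho^{d-1}+N^d\log N .
$$

The same count applies to $\beta,\beta'$. Summing over dyadic $\varrho$, the remaining pairs contribute

$$
\lesssim\sum_{\epsilon\lesssim\varrho\lesssim\varrho_0}\varrho^{-1}\big(\varrho^{d-1}+N^{-d}\log N\big)^2\lesssim\varrho_0+N^{\gamma-2(d-1)}\log^2N .
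$$

This proves (2.1).

Take a countable family of pairs $(\chi,h)$ whose positivity sets form a basis of the topology on $\{\text{independent pairs}\}\times\mathbb R$. A diagonal argument gives $\mathcal I$ along which $Z_N\to Y$ almost everywhere, for the whole family. When $Y(\mathrm A)>0$, the sum $Z_N(\mathrm A)$ has a nonzero term for all large $N\in\mathcal I$. We conclude by letting the supports shrink slowly to $(\alpha^*,\beta^*)$ and $\vartheta$. ∎

From now on, $\mathrm A$ has this property for every rational $\gamma\in(0,2(d-1))$. We fix one such $\gamma$, take $N\in\mathcal I$ large, and put

$$
v=N^{-\gamma/2}.
$$

### 2.2. A chain of rectangles

In the next lemma, lengths and angles are those of $\langle\cdot,\cdot\rangle_{\mathrm A}$.

**Lemma 2.2.** *For every $J\ge1$ there are distinct nonzero points $\sigma_0^*$ and $\sigma_l^*,\pi_l^*,\pi_l'^*$ $(1\le l\le J)$ of $\mathbb R^d$ such that:*

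1. *$\sigma_{l-1}^*,\sigma_l^*,\pi_l^*,\pi_l'^*$ are consecutive vertices of a rectangle;*
2. *these points and the origin form no right triangles other than the corners of these rectangles;*
3. *$|\sigma_0^*|_{\mathrm A}=1$, $|\pi_l^*|_{\mathrm A}\le2$, $|\pi_l'^*|_{\mathrm A}\le2$ and $|\sigma_J^*|_{\mathrm A}^2\ge J/2$.*

*Proof.* We work in a plane through the origin and argue by induction. Write $\sigma=\sigma_{l-1}^*$, and let $\beta^\perp$ be the rotation of $\beta$ by a right angle. The three new points will be

$$
\pi_l'^*=\sigma-\beta,\qquad\pi_l^*=\sigma-\beta+t\beta^\perp,\qquad\sigma_l^*=\sigma+t\beta^\perp .
$$

Each unwanted coincidence or right angle is a polynomial equation in $(\beta,t)$. We check that none holds identically.

Each new point ranges over an open set, which settles the equations involving only one of them. Three vertices of a nondegenerate rectangle form only the expected right angle. Finally, take two new points $x,y$ and an old point $q\ne\sigma$, and shrink the rectangle to $\sigma$. Then $\langle x-q,y-q\rangle_{\mathrm A}\to|\sigma-q|^2_{\mathrm A}\neq0$. The leading term of $\langle q-x,y-x\rangle_{\mathrm A}$ is $\langle q-\sigma,y-x\rangle_{\mathrm A}$, which is nonzero for a suitable orientation.

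The allowed parameters are thus dense. Choose them near $\beta=\sigma$, $t=1/|\sigma|_{\mathrm A}$. Then $\pi_l'^*$ is near $0$, the length of $\pi_l^*$ is near $1$, and

$$
|\sigma_l^*|_{\mathrm A}^2-|\sigma_{l-1}^*|_{\mathrm A}^2=|\pi_l^*|_{\mathrm A}^2-|\pi_l'^*|_{\mathrm A}^2\ge\tfrac12 .\qquad∎
$$

Put $L=J+1$ and fix algebraically independent numbers $c_1^*,\dots,c_L^*\in(1,2)$. Apply Lemma 2.1 to the sides $\sigma_l^*-\sigma_{l-1}^*$ and $\sigma_{l-1}^*-\pi_l'^*$, with $\vartheta=((c_L^*)^2-(c_l^*)^2)/4$. This gives integer vectors $\alpha_l,\beta_l$. Choose $\sigma_0\in\mathbb Z^d$ with $\sigma_0/N\to\sigma_0^*$, and set

$$
\sigma_l=\sigma_{l-1}+\alpha_l,\qquad\pi_l'=\sigma_{l-1}-\beta_l,\qquad\pi_l=\pi_l'+\alpha_l .
$$

Let $\Lambda\subset\mathbb Z^d$ be the set of these $3J+1$ points. After division by $N$, they converge to the points of Lemma 2.2.

We define velocities $c_j$, $|j|\le L$, by

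$$
c_0=0,\qquad c_L=c_L^*,\qquad c_l=\big(c_L^2-4v^{-2}\langle\alpha_l,\beta_l\rangle_{\mathrm A}\big)^{1/2}\ \ (1\le l\le J),\qquad c_{-j}=-c_j .
$$

Then $c_l\to c_l^*$. The longitudinal frequencies are $\xi_j=vc_j/2$.

### 2.3. The resonant transport system

We use the waves of frequency $(\xi_j,n)$, with $|j|\le L$ and $n\in\Lambda\cup\{0\}$. A triple of such waves, the second one conjugated, is resonant when

$$
\tfrac{v^2}4(c_{j_1}-c_{j_2})(c_{j_3}-c_{j_2})+\langle n_1-n_2,n_3-n_2\rangle_{\mathrm A}=0. \tag{2.2}
$$

**Lemma 2.3.** *For large $N$, (2.2) holds exactly in the following cases:*

1. *$j_2\in\{j_1,j_3\}$ and $n_2\in\{n_1,n_3\}$;*
2. *for some $1\le l\le J$, $\{j_1,j_3\}=\{\pm L\}$, $|j_2|=l$, $\{n_1,n_3\}=\{\sigma_{l-1},\pi_l\}$ and $n_2\in\{\sigma_l,\pi_l'\}$;*
3. *the previous case with $(L,\sigma_{l-1},\pi_l)$ and $(l,\sigma_l,\pi_l')$ exchanged.*

*In each case the outgoing wave belongs to the same family.*

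*Proof.* If $n_2\in\{n_1,n_3\}$, we are in the first case. Otherwise, Lemma 2.2 shows that the second term of (2.2) has size $N^2$, unless $(n_1,n_2,n_3)$ is a corner of one of the quartets. At such a corner, (2.2) becomes

$$
(c_{j_1}-c_{j_2})(c_{j_3}-c_{j_2})=\pm(c_l^2-c_L^2),
$$

with the plus sign when $n_2\in\{\sigma_l,\pi_l'\}$. By algebraic independence of the limits $c_j^*$, this holds for large $N$ only if it is a polynomial identity in $c_1,\dots,c_L$. The two factors on the left are then multiples of $c_l-c_L$ and $c_l+c_L$. This gives the second and third cases. ∎

Given amplitudes $a=(a_{j,n})$ and angles $\Psi\in\mathbb R^J$, put

$$
I_l=a_{L,\sigma_{l-1}}a_{-L,\pi_l}+a_{-L,\sigma_{l-1}}a_{L,\pi_l},\qquad O_l=a_{l,\sigma_l}a_{-l,\pi_l'}+a_{-l,\sigma_l}a_{l,\pi_l'},
$$

$$
Q_{j,n}(a;\Psi)=\frac{\partial}{\partial\bar a_{j,n}}\;4\operatorname{Re}\sum_{l=1}^Je^{i\Psi_l}I_l\overline{O_l}.
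$$

Note that $Q_{j,n}=0$ if $j=0$ or $n=0$. Let $X_j=\partial_t+c_j\partial_x$ and $|a|^2=\sum_{j,n}|a_{j,n}|^2$. Summing over the triples of Lemma 2.3 gives the system

$$
iX_ja_{j,n}=(2|a|^2-|a_{j,n}|^2)a_{j,n}+2\sum_{k\ne j}\sum_{m\ne n}a_{j,m}\bar a_{k,m}a_{k,n}+Q_{j,n}(a;0). \tag{2.3}
$$

By a solution of such a system we mean a continuous function that satisfies each equation in integral form along its characteristics. The next lemma is proved in Appendix A.

**Lemma 2.4 (Geometric optics).** *Fix $N$ large, and let $a$ be a compactly supported solution of (2.3) on $[0,T]\times\mathbb R$. Put*

$$
\mathcal E(t)=v\sum_{j,n}(1+\xi_j^2+|n|_{\mathrm A}^2)^s\|a_{j,n}(t)\|_{L^2}^2 .
$$

*There are solutions $U\in C([0,T'];H^\infty)$ of (NLS), with $U(0)\in C_c^\infty$, for which $\|U(0)\|_{H^s}^2$ and $\|U(T')\|_{H^s}^2$ are arbitrarily close to $\mathcal E(0)$ and $\mathcal E(T)$. The time $T'$ depends on the accuracy.*

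## 3. Nonlinear interactions in a trap

Define $\zeta^0\in\mathbb C^\Lambda$ by

$$
\zeta^0_{\sigma_0}=1,\qquad\zeta^0_{\sigma_l}=0,\qquad\zeta^0_{\pi_l}=\sqrt2,\qquad\zeta^0_{\pi_l'}=1\qquad(1\le l\le J).
$$

This section and Section 4.1 prove the following statement.

**Proposition 3.1 (Transfer).** *Fix $\eta>0$, let $\lambda=\lambda_N\to\infty$, and put $\mu=\lambda^{-3-3\eta}$. Along a subsequence of $\mathcal I$, there are times $T$ and compactly supported solutions of (2.3) on $[0,T]\times\mathbb R$ such that*

$$
\sum_j\|a_{j,0}(0)\|_{L^2}^2\lesssim\lambda^{2+3\eta},\qquad\sum_j\|a_{j,n}(0)\|_{L^2}^2=\mu\big(|\zeta_n^0|^2+o(1)\big)\quad(n\in\Lambda),
$$

*and*

$$
\sum_j\|a_{j,\sigma_J}(T)\|_{L^2}^2\ge\mu/2 .
$$

The trap will have length $K=\lambda^{1+\eta}$, and the nonlinear terms will have size $\kappa=\mu\lambda$. The time will be $T=\tau_*/\mu$, with $\tau_*$ independent of $N$. We record that

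$$
\kappa T\lesssim\lambda\ll K\ll(\kappa K)^{-1}=\lambda^{1+2\eta},\qquad\kappa^2K=\lambda^{-2\eta}\mu. \tag{3.1}
$$

### 3.1. Decomposition of the solution

Let $r_0(x)$ be a continuous function with $\lambda^{-1}\le r_0\le\lambda$. It is the density of the packet at rest. The beams have reference densities $r_j=\lambda^{-1}$, $j\neq0$. Let $\psi_1,\dots,\psi_J$ be real polynomials, to be chosen independently of $N$, and set $\psi_j=0$ for the other indices.

We look for a solution of the form

$$
a_{j,0}=B_je^{i\Phi_j},\qquad a_{j,n}=\sqrt\mu\,w_{j,n}e^{i\Phi_j}\ \ (n\in\Lambda),\qquad B_j=\big(r_j+\mu q_j-\mu|w_j|^2\big)^{1/2}. \tag{3.2}
$$

Here $w_j=(w_{j,n})_{n\in\Lambda}$ and $q_0=0$. For $j\ne0$ we write

$$
\Phi_j=\theta_j-\frac{4L-1}\lambda t-\frac2{c_j}\int_0^xr_0-\psi_j(\mu t).
$$

The unknowns are $w$ and the real functions $q_j,\theta_j$, $j\ne0$. Set

$$
\Theta_j=2\sum_{k\ne j}\frac{B_k}{B_j}\operatorname{Re}\langle w_j,w_k\rangle,\qquad\Psi_l=\psi_l(\mu t)+\theta_L+\theta_{-L}-\theta_l-\theta_{-l},
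$$

so that $\Psi_l=\Phi_L+\Phi_{-L}-\Phi_l-\Phi_{-l}$. Define a Hermitian matrix $M$ by

$$
M_{jj}=B_j^2-\mu\Theta_j,\qquad M_{jk}=2B_jB_k+2\mu\langle w_j,w_k\rangle\quad(j\ne k).
$$

The equation for $a_{j,0}$ is equivalent to the pair

$$
X_jB_j=2\mu\sum_{k\ne j}B_k\operatorname{Im}\langle w_j,w_k\rangle,\qquad X_j\Phi_j=-2\sum_k(r_k+\mu q_k)+B_j^2-\mu\Theta_j. \tag{3.3}
$$

Using the second of these, the equation for $a_{j,n}$ becomes

$$
iX_jw_{j,n}=\sum_kM_{jk}w_{k,n}-\mu\Big(|w_{j,n}|^2+2\sum_{k\ne j}|w_{k,n}|^2\Big)w_{j,n}+\mu Q_{j,n}(w;\Psi). \tag{3.4}
$$

This equation implies

$$
X_j|w_j|^2=-4B_j\sum_{k\neq j}B_k\operatorname{Im}\langle w_j,w_k\rangle+2\mu\operatorname{Im}\langle Q_j,w_j\rangle .
$$

Hence, given (3.4), the equations (3.3) for $j\ne0$ are equivalent to

$$
X_jq_j=2\mu\operatorname{Im}\langle Q_j,w_j\rangle,\qquad X_j\theta_j=\mu\Big(\psi_j'(\mu t)+q_j-2\sum_kq_k-|w_j|^2-\Theta_j\Big). \tag{3.5}
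$$

For $j=0$, the first equation in (3.3) is automatic because $Q_0=0$, and the second defines $\Phi_0$. Thus every solution of (3.4)–(3.5) with all $B_j>0$ yields a solution of (2.3).

We write (3.4) as $i\partial_tw=Hw+\mathcal N$, where $H=H[r_0]$ acts on each transverse mode $n$ by

$$
(Hw)_j=-ic_j\partial_xw_j+r_jw_j+2\sum_{k\ne j}\sqrt{r_jr_k}\,w_k .
$$

This operator is self-adjoint on $L^2(\mathbb R;\mathbb C^{2L+1})$, with domain $\{w_j\in H^1\text{ for }j\neq0\}$. Its off-diagonal entries are at most $2$.

Since $\mu/r_j\le\kappa$ and $\mu\sqrt{r_k/r_j}\le\kappa$, we have the following bound, uniformly in $x$.

**(N)** *For $w$, $q$ and $\tau=\mu t$ in a bounded set, $|\mathcal N|\lesssim\kappa|w|$ and the right-hand sides of (3.5) are $O(\kappa)$. The first derivatives of all these terms in $(w,q,\theta)$ are $O(\kappa)$. The same bounds hold for their holomorphic extensions to bounded complex values of $(\operatorname{Re}w,\operatorname{Im}w,q,\theta,\tau)$.*

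### 3.2. The trapped mode

For $\delta>0$, let $\mathcal Y$ be the space of continuous functions $f$ with $e^{\delta|x|}f\in L^2\cap L^\infty$.

**Lemma 3.2.** *For large $N$ there is a smooth function $\rho$, with $\lambda-4\le\rho\le\lambda$, such that $H=H[\rho]$ has a simple isolated eigenvalue $\omega$. Its normalized eigenfunction $\varphi$ can be chosen with the following properties.*

1. *$\varphi_{-j}=\overline{\varphi_j}$, and $g_l:=\int|\varphi_L|^2|\varphi_l|^2dx\gtrsim1$ for $1\le l\le J$.*
2. *For some $\delta>0$ independent of $N$, we have $\|\varphi\|_{\mathcal Y}\lesssim1$ and $\|(H-\omega)^{-1}\Pi^\perp\|_{\mathcal Y\to\mathcal Y}\lesssim1$, where $\Pi^\perp$ is the orthogonal projection onto $\varphi^\perp$.*

*Proof.* **Step 1: the modulation.** Let $c=\operatorname{diag}(c_1,\dots,c_L)$, $\mathbf e=L^{-1/2}(1,\dots,1)^\intercal$, and

$$
\mathsf m_0(x)=\mathrm{Id}+(\tanh x-1)\mathbf e\mathbf e^\intercal,\qquad\mathsf m=c^{1/2}\mathsf m_0c^{1/2}.
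$$

Set

$$
\nu_j=\frac{\lambda-W_0}{c_j}\ \ (j\neq0),\qquad W=W_0+2\sum_{1\le j\le k\le L}\mathsf m_{jk}(x)\sin\big((\nu_j+\nu_k)x\big),\qquad\rho=\lambda-\frac4W .
$$

The constant $W_0$ is independent of $N$ and so large that $W\ge1$.

Substitute $w_0=u_0$ and $w_j=e^{i\nu_jx}u_j$. Up to an operator of norm $O(\lambda^{-1})$, this transforms $H-\lambda$ into $H_1$, where

$$
(H_1u)_0=-\frac4Wu_0+2\sum_{k\ne0}e^{i\nu_kx}u_k,\qquad(H_1u)_j=(-ic_j\partial_x-W_0)u_j+2e^{-i\nu_jx}u_0 .
$$

Eliminating $u_0$ gives the Schur complement

$$
(Su)_j=(-ic_j\partial_x-W_0)u_j+W\sum_{k\ne0}e^{i(\nu_k-\nu_j)x}u_k\qquad(j\ne0).
$$

**Step 2: the averaged operator.** The numbers $1/c_j^*$ are linearly independent over $\mathbb Q$. Therefore $S=S^\flat+\mathcal O$, where, with $u_\pm=(u_{\pm1},\dots,u_{\pm L})$,

$$
S^\flat u=\big(-icu_+'-i\mathsf mu_-,\ \ icu_-'+i\mathsf mu_+\big).
$$

The entries of $\mathcal O$ are finite sums of terms $f(x)e^{i\nu x}$, with $f,f'$ bounded and $|\nu|\gtrsim\lambda$. An integration by parts gives

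$$
\|\mathcal O\|_{L^2\to L^2}\lesssim1,\qquad\|\mathcal O\|_{H^1\to H^{-1}}\lesssim\lambda^{-1}.
$$

We have $S^\flat=c^{1/2}S_0c^{1/2}$, where $S_0$ is the same operator with $c$ and $\mathsf m$ replaced by $\mathrm{Id}$ and $\mathsf m_0$. The operator $S_0$ does not depend on $N$. Its essential spectrum is $\mathbb R\setminus(-1,1)$, since $\mathsf m_0(\pm\infty)^2=\mathrm{Id}$. The equation $S_0u=0$ reads

$$
(u_+\pm u_-)'=\mp\mathsf m_0(u_+\pm u_-),
$$

and its $L^2$ solutions are the multiples of $u_+=u_-=\mathbf e\operatorname{sech}x$.

Thus $\ker S^\flat$ is spanned by a unit vector $u^\flat$, with $u^\flat_{\pm j}$ proportional to $c_j^{-1/2}\operatorname{sech}x$. Let $P$ be the orthogonal projection onto $u^\flat$. Then $\mathcal R=(S^\flat+P)^{-1}$ is uniformly bounded from $L^2$ to $H^1$, and by duality from $H^{-1}$ to $L^2$.

**Step 3: the eigenvalue.** We have $\|\mathcal R\mathcal O\mathcal R\|\lesssim\lambda^{-1}$, so

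$$
(S+P)^{-1}=\big(\mathrm{Id}-(\mathcal R\mathcal O)^2\big)^{-1}(\mathcal R-\mathcal R\mathcal O\mathcal R)=\mathcal R+O(\lambda^{-1}).
$$

Extend $P$ by zero on the component $u_0$. Since $W\sim1$, the Schur formula shows that $H_1+P$ has a uniformly bounded inverse. So does $H-\lambda+P$, in the new variables. As $P$ has rank one, there is $\delta_1>0$, independent of $N$, such that the spectral subspace of $H$ for $(\lambda-2\delta_1,\lambda+2\delta_1)$ has dimension at most one.

On the other hand, $u=(S+P)^{-1}u^\flat$ satisfies $u=u^\flat+O(\lambda^{-1})$ and $Su=O(\lambda^{-1})$ in $L^2$. Adding the component $u_0=\frac W2\sum_ke^{i\nu_kx}u_k$ gives a vector of norm comparable to one with $H_1u=O(\lambda^{-1})$.

Hence $H$ has exactly one eigenvalue $\omega=\lambda+O(\lambda^{-1})$ in that interval. Up to a phase, its eigenfunction is $O(\lambda^{-1})$-close to this vector after normalization. In particular,

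$$
g_l\ge\Big(\int_0^1|\varphi_L||\varphi_l|\Big)^2\gtrsim1 .
$$

The antilinear involution $(w_j)\mapsto(\overline{w_{-j}})$ commutes with $H$, so we can choose $\varphi$ invariant under it.

**Step 4: the weights.** Conjugation by $e^{\delta\langle x\rangle}$ changes $H$ by an operator of norm $O(\delta)$. For small $\delta<1$, the resolvent on the circle $|z-\omega|=\delta_1$ is therefore uniformly bounded on $L^2(e^{2\delta|x|}dx)$. By contour integration, so are the projection onto $\varphi$ and the operator $(H-\omega)^{-1}\Pi^\perp$. Applying the projection to $u^\flat$ gives the weighted $L^2$ bound on $\varphi$.

Finally, if $(H-\omega)y=f$, then

$$
|\partial_x(e^{-i\nu_jx}y_j)|\lesssim|y|+|f|\quad(j\ne0),\qquad(\omega-\rho)y_0=2\sqrt{\rho/\lambda}\sum_{j\ne0}y_j-f_0,
$$

and $\omega-\rho\gtrsim1$. The Sobolev embedding now turns the weighted $L^2$ bounds into bounds in $\mathcal Y$, first for $\varphi$ and then for $(H-\omega)^{-1}\Pi^\perp$. ∎

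### 3.3. The effective system

Suppose that all high modes occupy the trapped state: $w_{j,n}=z_n\varphi_j$ and $q=\theta=0$. The matrix $M$ is Hermitian and is the same for all $n$. Also, $I_l=2|\varphi_L|^2z_{\sigma_{l-1}}z_{\pi_l}$ and $O_l=2|\varphi_l|^2z_{\sigma_l}z_{\pi_l'}$. It follows that

$$
\langle\mathcal N_n,\varphi\rangle_{L^2}=b_0(z)z_n+\mu\,\mathcal V_n(\mu t,z), \tag{3.6}
$$

where $b_0$ is real and independent of $n$, and

$$
\mathcal V_n(\tau,z)=-b|z_n|^2z_n+\frac{\partial}{\partial\bar z_n}\sum_{l=1}^J16g_l\operatorname{Re}\big(e^{i\psi_l(\tau)}z_{\sigma_{l-1}}z_{\pi_l}\bar z_{\sigma_l}\bar z_{\pi_l'}\big).
$$

Here $b=\int\big(\sum_j|\varphi_j|^4+2\sum_j\sum_{k\ne j}|\varphi_j|^2|\varphi_k|^2\big)dx$.

The numbers $b$ and $g_l$ are bounded and do not depend on $\psi$. We pass to a subsequence along which they converge to $b^*$ and $g_l^*>0$, and we call $\mathcal V^*$ the limiting field. The *effective system* is

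$$
i\dot\zeta=\mathcal V^*(\tau,\zeta),\qquad\zeta(0)=\zeta^0. \tag{3.7}
$$

It conserves $|\zeta|$. The phases of the beams act on it as controls.

**Lemma 3.3.** *There are real polynomials $\psi_l$ and a time $\tau_*>0$ such that $|\zeta_{\sigma_J}(\tau_*)|^2\ge3/4$.*

*Proof.* First replace $e^{i\psi_l}$ by controls $u_l$ that either vanish or have modulus one. We switch them on one at a time. Write $\zeta_n=x_ne^{i\phi_n}$ with $\dot\phi_n=b^*x_n^2$. During the $l$-th stage, take

$$
u_l=i\exp\big(-i(\phi_{\sigma_{l-1}}+\phi_{\pi_l}-\phi_{\sigma_l}-\phi_{\pi_l'})\big).
$$

The system is then solved by

$$
x_{\sigma_{l-1}}=\cos\vartheta,\quad x_{\sigma_l}=\sin\vartheta,\quad x_{\pi_l}=\sqrt{2-\sin^2\vartheta},\quad x_{\pi_l'}=\sqrt{1+\sin^2\vartheta},
$$

where $\dot\vartheta=8g_l^*x_{\pi_l}x_{\pi_l'}\ge8g_l^*$ and the other $x_n$ are constant. The angle $\vartheta$ goes from $0$ to $\pi/2$ in finite time. After $J$ stages, $|\zeta_{\sigma_J}|=1$.

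These controls are weak-$*$ limits of functions $e^{i\psi_l}$ with $\psi_l$ polynomial. Indeed, we can replace the value $0$ by $e^{ik\tau}$ with $k$ large, and approximate the resulting phase in $L^1$. The system is affine in $(u_l,\bar u_l)$ and conserves $|\zeta|$. By the Arzelà–Ascoli theorem and uniqueness, the corresponding solutions converge uniformly. ∎

We fix these $\psi_l$ and $\tau_*$, and put $T=\tau_*/\mu$.

### 3.4. An approximate solution

Gronwall's inequality loses a factor $e^{C\kappa T}\le e^{C'\lambda}$ on $[0,T]$, so we need exponential accuracy. The following lemma, proved in Appendix A, provides it.

**Lemma 3.4 (Slow manifold).** *Let $\mathcal P\subset\mathbb R^m$ be compact, let $Y$ be a real Banach space, and let $\mathcal A$ be an operator on $Y$ with $\|\mathcal A^{-1}\|\le K_1$. Let $F$ and $G$ take values in $\mathbb R^m$ and $Y$. Assume that they extend holomorphically to $\{\operatorname{dist}(p,\mathcal P)<1\}\times\{\|y\|<1\}$, with norm at most $\kappa_1$. If $\kappa_1K_1\le1/16$, there is a real analytic map $h$ near $\mathcal P$, with values in the domain of $\mathcal A$, such that*

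$$
\|h\|\le2\kappa_1K_1,\qquad\big\|\mathcal Ah+G(p,h)-Dh\,F(p,h)\big\|\le\kappa_1\,2^{-\lfloor1/(8\kappa_1K_1)\rfloor}.
$$

We now truncate the trap. Fix a continuous $r_0$ with values in $[\lambda^{-1},\lambda]$, equal to $\rho$ for $|x|\le K$ and to $\lambda^{-1}$ for $|x|\ge K+1$.

**Lemma 3.5.** *There is a continuous function $(w^{\rm a},q^{\rm a},\theta^{\rm a})$ on $[0,T]\times\mathbb R$ such that:*

1. *$w^{\rm a}$ is supported in $|x|\le K$, and $|w^{\rm a}|+|q^{\rm a}|\lesssim1$;*
2. *it solves (3.4)–(3.5) up to a residual supported in $|x|\le K$ and bounded by $Ce^{-\delta K}$;*
3. *$\|w^{\rm a}_{\cdot,n}(t)\|_{L^2}=|\zeta_n(\mu t)|+o(1)$ uniformly on $[0,T]$, for $n\in\Lambda$.*

*Proof.* We first consider an auxiliary system. We impose (3.4) on $\mathbb R$, with the untruncated density $\rho$. We impose (3.5) only on $[-K,K]$, with $q_j=\theta_j=0$ at $x=-K\operatorname{sgn}c_j$. In (3.4), the functions $q$ and $\theta$ are extended by their boundary values outside this interval. Write

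$$
w_{\cdot,n}=e^{-i\omega t}(z_n\varphi+f_n),\quad f_n\perp\varphi,\qquad p=(z,\mu t),\qquad y=(f,q,\theta).
$$

The nonlinear terms are compatible with a common phase rotation of $w$. The system therefore takes the form

$$
\dot p=F(p,y),\qquad\dot y=\mathcal Ay+G(p,y).
$$

We measure $f_n$ in $\mathcal Y\cap\varphi^\perp$ and $q_j,\theta_j$ in $C([-K,K])$. The operator $\mathcal A$ acts as $-i(H-\omega)$ on $f_n$, and as $-c_j\partial_x$, with the above boundary condition, on $q_j$ and $\theta_j$. By Lemma 3.2, $\|\mathcal A^{-1}\|\lesssim K$.

By (N), Lemma 3.4 applies with $\kappa_1=C\kappa$, $K_1=CK$ and $\mathcal P=\{|z|\le|\zeta^0|+1\}\times[0,\tau_*]$. It gives $h=O(\kappa K)$. By (3.1), the defect is $O(e^{-\delta K})$.

Solve $\dot p=F(p,h(p))$ with $p(0)=(\zeta^0,0)$, and put $y=h(p)$. Cauchy's estimate gives

$$
F(p,h(p))-F(p,0)=O(\kappa^2K)=o(\mu).
$$

By (3.6), the function $z\exp\big(i\int_0^tb_0\big)$ solves (3.7), in the time $\tau=\mu t$, up to an error $o(1)$. Gronwall's inequality on the fixed interval $[0,\tau_*]$ shows that $p$ stays in $\mathcal P$ and that $|z_n(t)|=|\zeta_n(\mu t)|+o(1)$.

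Let $\chi$ be supported in $(-K,K)$ and equal to one for $|x|\le K-1$, with $\chi,\chi'$ uniformly bounded. Set $w^{\rm a}=\chi w$, and $(q^{\rm a},\theta^{\rm a})=(q,\theta)$ on $[-K,K]$. Since $|w|\lesssim e^{-\delta|x|}$, the cutoff adds only $O(e^{-\delta K})$ to the residual.

It remains to define $q^{\rm a}$ and $\theta^{\rm a}$ for $|x|>K$, where $w^{\rm a}=0$. There (3.5) is a triangular linear transport system with nonzero speeds. Extend the traces at $x=\pm K$ by constants outside $0\le t\le T$, and solve this system exactly from these traces. The functions $q_j^{\rm a}$ are constant along characteristics, so they remain bounded. ∎

## 4. A priori bounds and unbounded orbits

### 4.1. A priori bounds

*Proof of Proposition 3.1.* Let $(w,q,\theta)$ be the local solution of (3.4)–(3.5) with the same initial value as the approximate solution. Let $E$ be the difference of the two, and let $E_j$ collect its components with velocity $c_j$. Then $E(0)=0$, and $E(t)$ is supported in $|x|\le K+2t$. The solution continues as long as $\|E\|_{L^\infty}\le1$. We work on a subinterval $[0,T_1]$ of $[0,T]$ where this bound holds.

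**Step 1: the $L^2$ bound.** The linear part preserves the $L^2$ norm. By (N) and Lemma 3.5,

$$
\|E(t)\|_{L^2}\le C\kappa\int_0^t\|E\|_{L^2}\,dt'+CTK^{1/2}e^{-\delta K}.
$$

Since $\kappa T\lesssim\lambda$, we obtain $\|E(t)\|_{L^2}\le e^{C\lambda-\delta K}$. Here and below, powers of $\lambda$ are absorbed by increasing $C$.

**Step 2: the $L^\infty$ bound.** The equations now give $\|X_kE_k(t)\|_{L^2}\le e^{C\lambda-\delta K}$. We integrate along the characteristics of $X_k$ and use Minkowski's inequality. For $j\ne k$ this yields

$$
\sup_x\|E_k(t,x+c_jt)\|_{L^2_t(0,T_1)}\le|c_j-c_k|^{-1/2}\int_0^{T_1}\|X_kE_k\|_{L^2}\,dt\le e^{C\lambda-\delta K}.
$$

The diagonal potentials in $H$ are real and its off-diagonal entries are bounded. Hence

$$
X_j|E_j|\le C\kappa|E_j|+C\sum_{k\ne j}|E_k|+Ce^{-\delta K}.
$$

The Cauchy–Schwarz and Gronwall inequalities along the characteristics of $X_j$ give $\|E\|_{L^\infty}\le e^{C\lambda-\delta K}$. This tends to zero by (3.1). The solution therefore exists on $[0,T]$. Through (3.2), it defines a solution $a$ of (2.3). By Lemmas 3.3 and 3.5, the modes $n\in\Lambda$ have the required masses at times $0$ and $T$.

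**Step 3: truncation of the beams.** Multiply $a(0)$ by a continuous cutoff with values in $[0,1]$, equal to one for $|x|\le K+5T$ and to zero for $|x|\ge K+6T$. By finite speed of propagation, the solution is unchanged in $|x|\le K+5T-2t$.

In $|x|\ge K+2t$, only the modes $n=0$ are present, and (2.3) reduces to

$$
iX_ja_{j,0}=(2|a|^2-|a_{j,0}|^2)a_{j,0}.
$$

This system is globally solvable, because each modulus is transported.

The two regions cover $[0,T]\times\mathbb R$. We obtain a compactly supported solution with the same high modes, and

$$
\sum_j\|a_{j,0}(0)\|_{L^2}^2\lesssim\lambda K+\frac{K+T}\lambda\lesssim\lambda^{2+3\eta}.\qquad∎
$$

### 4.2. Proof of the main theorems

*Proof that Theorem 1.2 implies Theorem 1.1.* For $R\in\mathbb N$, let

$$
\mathcal F_R=\big\{U(0)\in H^s:\ \|U(t)\|_{H^s}\le R\text{ for all }t\ge0\big\}.
$$

This set is invariant under translations in $x$. It is weakly sequentially closed, by the weak continuity of the flow recalled in Appendix A.

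Suppose that $\mathcal F_R$ contains a ball of center $V$ and radius $2\varepsilon$, and let $\|U_0\|_{H^s}\le\varepsilon$. Then $V+U_0(\cdot-k,\cdot)\in\mathcal F_R$ for every $k$, and hence $V(\cdot+k,\cdot)+U_0\in\mathcal F_R$. These functions converge weakly to $U_0$ as $k\to\infty$. Thus $\mathcal F_R$ contains every $U_0$ with $\|U_0\|_{H^s}\le\varepsilon$, which contradicts Theorem 1.2.

Each $\mathcal F_R$ is therefore closed and nowhere dense, and Baire's theorem concludes the proof. For Remark 1.4, we include forward global existence in the definition of $\mathcal F_R$. ∎

*Proof of Theorem 1.2.* Since $s<\frac54(d-1)$, there is a rational $\gamma$ with

$$
\tfrac85s<\gamma<\min\big(2(d-1),4s\big).
$$

Given $J$ and $\eta$, define $\mu$ and $\lambda$ by

$$
v\mu N^{2s}=J^{-(1+s)/2},\qquad\lambda=\mu^{-1/(3+3\eta)} .
$$

Then $\mu\sim N^{\gamma/2-2s}\to0$, so Proposition 3.1 applies.

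The modes $n=0$ contribute to $\mathcal E(0)$ at most

$$
Cv\lambda^{2+3\eta}\lesssim N^{e(\eta)},\qquad e(\eta)=-\frac\gamma2+\Big(2s-\frac\gamma2\Big)\frac{2+3\eta}{3+3\eta}.
$$

Since $e(0)=(8s-5\gamma)/6<0$, we can fix $\eta>0$ with $e(\eta)<0$. Proposition 3.1 and Lemma 2.2 then give, along a subsequence,

$$
\mathcal E(0)\le(1+3\cdot4^sJ)\,J^{-(1+s)/2}+o(1),\qquad\mathcal E(T)\ge2^{-s-1}J^{(s-1)/2}-o(1).
$$

As $s>1$, we can choose first $J$ and then $N$ so that $\mathcal E(0)<\varepsilon^2$ and $\mathcal E(T)>R^2$. Lemma 2.4 completes the proof. ∎

## Appendix A. Some standard lemmas

*Proof of Lemma 2.4.* In this proof $N$ is fixed, and constants may depend on it. The semilinear system (2.3) is locally well-posed in the uniform norm, and smooth solutions stay smooth while they are bounded. After a small perturbation of the data, we may assume that $a$ is smooth and compactly supported.

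For $\epsilon>0$, put

$$
U^0=\epsilon^{1/2}\sum_{j,n}a_{j,n}\Big(\epsilon t,\frac{\epsilon x}v\Big)e^{i(\xi_jx+n\cdot y-(\xi_j^2+|n|_{\mathrm A}^2)t)},\qquad0\le t\le T'=T/\epsilon .
$$

Then $\|U^0(t)\|_{H^s}^2=\mathcal E(\epsilon t)+o(1)$ as $\epsilon\to0$. Consider the norm

$$
\|f\|_\epsilon=\epsilon^{-1/2}\|\widehat f\|_{L^1(\mathbb R\times\mathbb Z^d)}+\|f\|_{H^s}.
$$

It is preserved by $e^{it\Delta_{\mathrm A}}$, and $\|U^0\|_\epsilon\lesssim1$. Young's inequality gives

$$
\|f_1\bar f_2f_3\|_\epsilon\lesssim\epsilon\|f_1\|_\epsilon\|f_2\|_\epsilon\|f_3\|_\epsilon .
$$

By Lemma 2.3 and (2.3), $(i\partial_t+\Delta_{\mathrm A})U^0$ equals the resonant part of $|U^0|^2U^0$, up to $O(\epsilon^2)$ in this norm. There are finitely many non-resonant terms. Divide each of them by the nonzero value of the symbol of $i\partial_t+\Delta_{\mathrm A}$ at its space-time frequency, and call the sum $U^1$. Then $\|U^1\|_\epsilon\lesssim\epsilon$, and $U^0+U^1$ solves (NLS) up to $O(\epsilon^2)$.

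Let $U$ be the solution with datum $U^0(0)$. Duhamel's formula and Gronwall's inequality give $\|U-U^0\|_\epsilon\lesssim\epsilon$ on $[0,T/\epsilon]$. Higher regularity persists because $\widehat U$ stays bounded in $L^1$. ∎

*Proof of Lemma 3.4.* Put $\epsilon=\kappa_1K_1$ and $k_*=\lfloor1/(8\epsilon)\rfloor$. For $0\le k\le k_*$, let $D_k$ be the complex neighborhood of $\mathcal P$ of radius $1-k/(2k_*)$. Define

$$
h_0=0,\qquad h_{k+1}=\mathcal A^{-1}\big(Dh_k\,F(p,h_k)-G(p,h_k)\big),\qquad d_k=h_{k+1}-h_k .
$$

We claim that $\|\mathcal Ad_k\|\le2^{-k}\kappa_1$ on $D_k$, and hence $\|d_k\|\le2^{-k}\epsilon$. This is clear for $k=0$. Assume it up to $k-1$, so that $\|h_k\|,\|h_{k-1}\|\le2\epsilon$ on $D_{k-1}$. We have

$$
\mathcal Ad_k=Dd_{k-1}\,F(p,h_k)+Dh_{k-1}\big(F(p,h_k)-F(p,h_{k-1})\big)-\big(G(p,h_k)-G(p,h_{k-1})\big).
$$

By Cauchy's estimates, $F$ and $G$ are $2\kappa_1$-Lipschitz in $y$ on $\|y\|\le1/2$. On $D_k$, the same estimates give $\|Dd_{k-1}\|\le2k_*2^{1-k}\epsilon$ and $\|Dh_{k-1}\|\le4k_*\epsilon\le1$. Therefore

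$$
\|\mathcal Ad_k\|\le\kappa_1(2k_*+4)2^{1-k}\epsilon\le2^{-k}\kappa_1 ,
$$

which proves the claim. We take $h=h_{k_*}$, whose defect is $-\mathcal Ad_{k_*}$. ∎

**The Cauchy theory.** Let $d=2$. The usual theory applies to every matrix $\mathrm A$, for the following reason. In any ball of radius $N\ge2$ in $\mathbb R\times\mathbb Z^2$, the set

$$
\big\{(\xi,n):\ \big|\xi^2+|n-n_0|_{\mathrm A}^2-\tau\big|\le1\big\}
$$

has measure $O(N\log N)$, uniformly in $n_0\in\mathbb R^2$ and $\tau\in\mathbb R$. Indeed, once one coordinate of $n$ is fixed, the measure in the other two variables is $O(\log N)$.

As in [Bou93, TT01], this gives the bilinear $L^2$ Strichartz estimate on unit time intervals, with loss $\min(N_1,N_2)^{1/2+}$. The $X^{s,b}$ argument of [Bou93, BGT05] then yields local well-posedness for $s>1/2$, with uniqueness in $X^{s,b}$ and persistence of regularity. Conservation of mass and energy gives global solutions for $s\ge1$.

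Now let $U_k$ be solutions bounded in $L^\infty([0,T];H^s)$, with $U_k(0)\rightharpoonup U_0$. They are bounded in $X^{s,b}([0,T])$. By the equation and Rellich's theorem, a subsequence converges in $C([0,T];L^4_{\rm loc})$. The limit is a solution in $X^{s,b}$ with datum $U_0$. By uniqueness, $U_k(t)\rightharpoonup U(t)$ for each $t$, where $U$ is the solution issued from $U_0$. For $d\ge3$ and $s>(d+1)/2$, the same argument works with uniqueness in $L^\infty_tH^s$, since $H^s$ is an algebra.
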